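\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\dd}{{\rm d}}
\newcommand{\rk}{{\rm rk}\,}
\newcommand{\ev}{{\rm ev}}

\title{Interpolation on Shimura curves and\\ irrationality measures of Gamma quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that $\Gamma(r)/\sqrt\pi$ and $\Gamma(r)/\Gamma(s)$ are never Liouville numbers when $r,s\in\Q\setminus\Z$. More generally, divide by $\sqrt\pi$ the periods of any abelian varieties with complex multiplication. We show that a non-zero value of an integer polynomial at these numbers is bounded from below by a power of its height, with an exponent polynomial in the degree. The proof uses Shidlovsky's lemma at several points to obtain an interpolation theorem. This theorem is applied at many isogenous points of a compact Shimura curve, and it provides the non-vanishing needed in a determinant argument of Siegel's type.
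\end{abstract}

\bigskip

\noindent MSC 2020: 11J82 (Primary); 11J91, 11G15, 11G18 (Secondary).

\section{Introduction}

It is expected that no period is a Liouville number (see \cite{Wald}). For Gamma values at rational points, this is known in two situations. The first is that of denominators 2, 3, 4 and 6, by work of Mahler \cite{Mahler}, Philippon \cite{Philippon} and Bruiltet \cite{Bruiltet}; the last two give quantitative forms of Chudnovsky's theorem \cite{Chud}. The second is that of a Beta value, or a quotient of two Beta values, to which linear forms in abelian logarithms apply (see \cite{Gaudron}). As far as we know, the question has remained open for numbers as simple as $\Gamma(1/5)/\sqrt\pi$ or $\Gamma(1/3)/\Gamma(1/4)$. They are non-linear expressions in abelian integrals, and they do not come from a single elliptic curve.

We answer it here for every number which is algebraic over the field generated by the $\Gamma(r)/\sqrt\pi$, $r\in\Q\setminus\Z$. Such numbers reappear, up to algebraic operations, at all points of an isogeny class on a suitable Shimura curve. About $D^2$ of these points have degree at most $D$. We use them all at once, in such a way that each point costs only its own degree and not that of the compositum. The tool for this is an interpolation theorem, which we describe first.

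\bigskip

Let $\Omega\subset\C$ be an open disk, $q\in\Z[z]$ a non-zero polynomial, and $\partial=q\frac{\dd}{\dd z}$. Let $\calL$ be a finitely generated $\Q[z]$-module of functions holomorphic on $\Omega$, such that $\partial\calL\subset\calL$. It is free, of rank $\ell$ say. We fix a basis and write $\deg F$ for the largest degree of a coordinate of $F\in\calL$. There is an integer $c_0\geq0$ such that $\deg\partial F\leq\deg F+c_0$ for all $F$. We call a submodule $S\subset\calL$ {\em closed} if $\partial S\subset S$ and $\calL/S$ is torsion-free.

Let $W\subset\Omega$ be a finite non-empty set of algebraic numbers at which $q$ does not vanish. For a closed submodule $S$ we put
$$\calV(S)=\{(F(w))_{w\in W},\ F\in S\}\subset\C^W \quad\mbox{ and }\quad \nu(S)=\dim_\Q\calV(S).$$

\begin{Th}\label{thmult}
Let $F\in\calL$ be non-zero, and let $S$ be the smallest closed submodule containing $F$. If $T\geq1$ and $F$ vanishes with order at least $T+\ell$ at every point of $W$, then
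$$T\,\nu(S)\leq(\deg F+c_0\ell)\,\rk S.$$
\end{Th}

This is a form of Shidlovsky's lemma \cite[Chapter 3]{Shid} with several points and several solutions at each point. Estimates of this kind are due to Bertrand--Beukers \cite{BB}, Bertrand \cite{Bertrand} and Fischler \cite[\S 3.1]{Fischler}. We need only ordinary points, and in this case a short proof can be included.

We shall use it through the following consequence. For $F\in\calL$ let
$$J_T(F)=\Big(\frac{q(w)^t}{t!}F^{(t)}(w)\Big)_{w\in W,\ 0\leq t<T}\in(\C^W)^T.$$

\begin{Th}\label{thinterp}
Assume that $\nu(\calL)<\rk\calL$. Then there is a closed submodule $S$, such that $\calV(S)$ contains a $\C$-basis of $\C^W$ and, for every sufficiently large $T$,
$$J_T\big(\{F\in S,\ \deg F<T\}\big)=\calV(S)^T.$$
\end{Th}

No irreducibility assumption is made on $\calL$. What matters for Diophantine approximation is that $S$ does not depend on $T$.

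\bigskip

We now state the applications. The height $H(P)$ of a polynomial is the largest modulus of its coefficients, and degrees are total degrees.

\begin{Th}\label{thgamma}
Let $N$ be a positive integer with $\varphi(N)\geq4$. There is a constant $\kappa$, depending only on $N$, with the following property. For every $d\geq1$ there is $c>0$ such that, for every $P\in\Z[X_1,\ldots,X_{N-1}]$ of degree at most $d$, the number
$$\Xi=P\Big(\frac{\Gamma(1/N)}{\sqrt\pi},\ldots,\frac{\Gamma((N-1)/N)}{\sqrt\pi}\Big)$$
is either zero or satisfies
$$|\Xi|\geq c\,H(P)^{-\kappa\,(d\log^2(2d))^{\varphi(N)}}.$$
Moreover, no Liouville number is algebraic over the field generated by the numbers $\Gamma(r)/\sqrt\pi$, $r\in\Q\setminus\Z$.
\end{Th}

In particular $\Gamma(r_1)\cdots\Gamma(r_n)/(\Gamma(s_1)\cdots\Gamma(s_n))$ has a finite irrationality exponent for all $r_i,s_i\in\Q\setminus\Z$.

Theorem \ref{thgamma} is the cyclotomic case of a result on complex multiplication. Let $K\subset\C$ be a CM field, Galois over $\Q$, of degree $2g\geq4$. We say that an abelian variety $E$ over $\Qbar$ is {\em split by $K$} if it is isogenous to a product of abelian varieties with complex multiplication by subfields of $K$. Every CM abelian variety is split by some such $K$. Let $\calP_K$ be the algebraic closure in $\C$ of the field generated by all numbers
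$$\frac1{\sqrt\pi}\int_\gamma\omega,\qquad E\mbox{ split by }K,\quad \omega\in H^1_{\rm dR}(E/\Qbar),\quad \gamma\in H_1(E(\C),\Z).$$

\begin{Th}\label{thcm}
Let $\xi_1,\ldots,\xi_s\in\calP_K$. There is a constant $\kappa$ with the following property. For every $d\geq1$ there is $c>0$ such that every $P\in\Z[X_1,\ldots,X_s]$ of degree at most $d$ with $P(\xi_1,\ldots,\xi_s)\neq0$ satisfies
$$|P(\xi_1,\ldots,\xi_s)|\geq c\,H(P)^{-\kappa\,(d\log^2(2d))^{2g}}.$$
In particular $\calP_K$ contains no Liouville number, and no $U$-number in Mahler's classification.
\end{Th}

For homogeneous $P$ the factor $\sqrt\pi$ plays no role. Thus Theorem \ref{thcm} gives lower bounds of Baker's type for forms of any degree in the periods themselves. We point out three limitations. The method does not reach the number $\Gamma(r)$ itself. The exponent is roughly the square of the one given by Dirichlet's box principle in $g$ variables. Finally, we do not make $c$ explicit.

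\bigskip

The corresponding qualitative question is to decide when $\Xi=0$; it is part of the Rohrlich--Lang conjecture. A proof of that conjecture has just been announced by Goel \cite{Goel}, and general results on algebraic relations among periods by OpenAI \cite{OpenAI}; see also \cite{Xiang}. We have not examined these preprints and use nothing from them. A statement of algebraic independence does not imply Theorem \ref{thgamma} or \ref{thcm}, since Liouville numbers may well be algebraically independent.

Besides Shidlovsky's lemma, the proof borrows several known ideas. Points of varying degrees occur in the versions of the Schneider--Lang criterion due to Bertrand and to Chudnovsky (see \cite{Chud}). Isogenous points are used in the proof of the Mahler--Manin conjecture \cite{BDGP}. The bound for denominators of products of $G$-functions in \S\ref{subsecestim} is found in \cite{Andre}, and the analytic estimate there is Laurent's bound for interpolation determinants \cite{Laurent}. The final argument is Siegel's. As in \cite[Proposition 1]{FischlerSiegel}, we apply it to a family of linear forms which need not have full rank.

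\bigskip

In \S\ref{secfive} we outline the argument for denominator 5. Theorems \ref{thmult} and \ref{thinterp} are proved in \S\ref{seczero}. In \S\ref{secdio} we prove a general result on $G$-functions, and deduce Theorems \ref{thgamma} and \ref{thcm} from it and from a geometric proposition. This proposition is established in \S\ref{secgeom}.

\section{The case of denominator 5}\label{secfive}

This section is only a sketch, and is not used later. Let $K=\Q(e^{2i\pi/5})$, so that $g=2$. The numbers $\Gamma(1/5)/\sqrt\pi$ and $\Gamma(2/5)/\sqrt\pi$ are algebraic over $\Q(u_1,u_2)$, where $u_1$ and $u_2$ are quotients of periods of two abelian surfaces $E$, $E'$ with complex multiplication by $K$. We want a lower bound for $|P(u_1,u_2)|$, where $P$ has degree $d$ and height $H$.

The product $E\times E'$ is a fiber of a family of abelian fourfolds over a compact Shimura curve. The monodromy is dense in ${\rm SL}_2\times{\rm SL}_2$, so six of the period functions are algebraically independent. In a fixed disk on the curve there is a set $W$ of about $D^2/\log D$ points, of degree at most $D$ and height $O(\log D)$, whose fibers are isogenous to $E\times E'$. After a constant rescaling, the period functions take at these points values which are linear in $1$, $u_1$, $u_2$.

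Let $m$ be large, and $D=m^2$. Let $\calL$ be generated by the monomials of degree at most $m$ in the period functions, multiplied by those of degree at most $m$ in $u_1,u_2$. Suppose for simplicity that the latter monomials are linearly independent. Then
$$\rk\calL\gg m^6\cdot m^2\qquad\mbox{ and }\qquad\nu(\calL)\ll\#W\cdot D\cdot m^2\ll m^8/\log m.$$
So Theorem \ref{thinterp} applies. This step does not involve $P$.

We now view the jets $J_T(F)$ as vectors with rational coordinates, and adjoin the multiples of $P(u_1,u_2)$. From these vectors we form a non-zero integer determinant. For each of the $T\#W$ entries of a jet, its logarithm receives three contributions:
\begin{itemize}
\item the multiples of $P$ cost $O(Dm^2\log H)$;
\item modulo these multiples only $O(Ddm)$ coordinates remain, and they cost $O(Ddm\,T\log m)$;
\item if $|P(u_1,u_2)|\leq2^{-T\#W}$, analyticity gives a gain of order $T\#W$.
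\end{itemize}
Theorem \ref{thinterp} is what makes this gain available. It exceeds the second cost as soon as $m$ is a large multiple of $d\log^2(2d)$. Then $T\#W\ll m^4\log H$, and this is the lower bound we want.

\section{Zero estimates}\label{seczero}

We keep the notation of Theorems \ref{thmult} and \ref{thinterp}. Let $\Pi\in\Q[z]$ be a squarefree polynomial vanishing on $W$.

\subsection{Multiplicity estimate}

Let $S$ be a closed submodule. Then $\calV(S)$ is a quotient of $S/\Pi S$, so $\nu(S)$ is finite. A polynomial $\alpha\in\Q[z]$ acts on $\calV(S)$ by multiplying the entry of index $w$ by $\alpha(w)$. This action is injective when $\alpha$ has no zero in $W$. Hence
\begin{equation}\label{equnit}
\alpha\,\calV(S)=\calV(S)\quad\mbox{ if $\alpha$ has no zero in $W$.}
\end{equation}

\begin{Lem}\label{lemjets}
For every closed submodule $S$ and every $T\geq1$ we have $J_T(S)=\calV(S)^T$.
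\end{Lem}

\begin{proof}
Let $F\in S$. The identity $q^{t+1}F^{(t+1)}=\partial(q^tF^{(t)})-tq'q^tF^{(t)}$ shows that $q^tF^{(t)}\in S$ for all $t$. Thus $J_T(S)\subset\calV(S)^T$.

For $t<T$, the components of $J_T(\Pi^tF)$ of order less than $t$ are zero. Its component of order $t$ is $(q\Pi')^t\cdot(F(w))_{w\in W}$, which by Eq. \eqref{equnit} is an arbitrary element of $\calV(S)$. Surjectivity follows.
\end{proof}

Let us prove Theorem \ref{thmult}. Let $r$ be the largest integer such that $F,\partial F,\ldots,\partial^{r-1}F$ are linearly independent over $\Q(z)$. Their $\Q(z)$-span is stable under $\partial$, and its intersection with $\calL$ is $S$. So $r=\rk S\leq\ell$.

Let $S_0$ be the $\Q[z]$-module generated by these $r$ functions. They vanish with order at least $T$ on $W$, so $S_0\subset\ker J_T$. Lemma \ref{lemjets} gives
$$T\,\nu(S)\leq\dim_\Q S/S_0=\deg\Delta,$$
where $\Delta\in\Q[z]$ is the determinant of the $r$ functions in a basis of $S$. Now $\Delta$ divides every $r\times r$ minor of the matrix of their coordinates in the basis of $\calL$. One of these minors is non-zero, and its degree is at most $r(\deg F+c_0\ell)$. This proves Theorem \ref{thmult}.

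\subsection{Interpolation}

Let us prove Theorem \ref{thinterp}. Among the closed submodules $S$ such that $\nu(S)<\rk S$, choose one of minimal rank $r$. It exists since $\calL$ is such a submodule, and $r\geq1$.

\bigskip

\noindent{\bf Step 1:} Independent elements of small degree in $\ker J_T$.

\medskip

The $\Q$-vector space of all $F\in S$ with $\deg F\leq T-c_0\ell-1$ has dimension at least $rT-O(1)$. Its image under $J_{T+\ell}$ has dimension at most $(r-1)(T+\ell)$. So for $T$ large it contains some $F\neq0$ which vanishes with order at least $T+\ell$ on $W$.

Let $S'\subset S$ be the smallest closed submodule containing $F$. Theorem \ref{thmult} gives $T\nu(S')\leq(T-1)\rk S'$. Thus $\nu(S')<\rk S'$, and $\rk S'=r$ by minimality. It follows that the functions $F_i=\partial^{i-1}F$, $1\leq i\leq r$, are linearly independent over $\Q(z)$. They belong to $S\cap\ker J_T$ and have degree less than $T$.

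\bigskip

\noindent{\bf Step 2:} Reduction of the degree.

\medskip

By Lemma \ref{lemjets}, any element of $\calV(S)^T$ can be written $J_T(G)$ with $G\in S$. We have $G=\sum_iR_iF_i$ with $R_i\in\Q(z)$. Let $Q_i$ be the polynomial part of $R_i$, and put
$$G_1=G-\sum_iQ_iF_i=\sum_i(R_i-Q_i)F_i.$$
The first expression shows that $G_1\in S$ and $J_T(G_1)=J_T(G)$. The second shows that $\deg G_1<T$.

\bigskip

\noindent{\bf Step 3:} The space $\calV(S)$ spans $\C^W$ over $\C$.

\medskip

Let $w\in W$. Applying $q^t(\frac{\dd}{\dd z})^t$, for a suitable $t$, to a non-zero element of $S$, we get an element of $S$ which does not vanish at $w$. The $\C$-span of $\calV(S)$ is stable under multiplication by $\C[z]$. By Lagrange interpolation it therefore contains the coordinate vector of index $w$. This proves Theorem \ref{thinterp}.

\section{Diophantine part of the proof}\label{secdio}

We state the general result in \S\ref{subsecmain}, and deduce Theorems \ref{thgamma} and \ref{thcm}. Its proof occupies \S\S\ref{subsecconstr}--\ref{subsecdet}.

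\subsection{The general theorem and its consequences}\label{subsecmain}

Let $A\in M_n(\Q(z))$, and let $q\in\Z[z]$ be non-zero with $qA\in M_n(\Z[z])$. Define $B_t\in M_n(\Q[z])$ by $B_0={\rm Id}$ and
\begin{equation}\label{eqBt}
(t+1)B_{t+1}=qB_t'+B_t(qA-tq'\,{\rm Id}).
\end{equation}
Then every solution of $f'=Af$ satisfies $q^tf^{(t)}/t!=B_tf$. Let $\delta_t$ be the least common denominator of the coefficients of $B_0,\ldots,B_t$. The system satisfies {\em Galochkin's condition} if $\log\delta_t=O(t)$.

By a {\em $G$-datum} we mean such a system (with $q$) satisfying Galochkin's condition, a closed disk $|z-z_0|\leq R$, and a solution $f={}^t(f_1,\ldots,f_n)$ holomorphic in a neighborhood of this disk. The polynomial $q$ may vanish in the disk. We denote by $\tau$ the transcendence degree of $\C(z,f_1,\ldots,f_n)$ over $\C(z)$.

Let $\theta\in\C^g$ with $g\geq1$. An algebraic number $w$ is {\em $(D,h)$-special} for $\theta$ if:
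\begin{itemize}
\item $|w-z_0|\leq R/4$ and $q(w)\neq0$;
\item its absolute logarithmic Weil height $h(w)$ is at most $h$;
\item there is a number field $K_w\subset\C$ of degree at most $D$, containing $w$, such that
$$f_i(w)\in K_w+K_w\theta_1+\cdots+K_w\theta_g\quad\mbox{ for all }i.$$
\end{itemize}

\begin{Th}\label{thprinc}
Given a $G$-datum and $\theta\in\C^g$, there is a constant $c_1\geq1$ with the following property. Let $d,D\geq1$ and $m\geq2$ be integers, and let $h\geq1$. Assume that there is a set $W$ of $(D,h)$-special numbers such that
\begin{equation}\label{eqhyp}
c_1\,D\,d\,m^{g-1}(h+\log m)\ \leq\ \#W\ \leq\ \frac{m^\tau}{c_1D}.
\end{equation}
Then there is $c>0$ such that every non-zero $P\in\Z[X_1,\ldots,X_g]$ of degree at most $d$ satisfies
$$|P(\theta)|\geq c\,H(P)^{-c_1Dm^g}.$$
\end{Th}

To apply this result we recall some facts on CM periods. Let $K$ be as in Theorem \ref{thcm}, and identify its embeddings with the elements of ${\rm Gal}(K/\Q)$. We write $x\sim y$ if $x/y\in\Qbar^*$.

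Let $\Psi$ be a CM type of $K$ and $\sigma\in{\rm Gal}(K/\Q)$. Take an abelian variety over $\Qbar$ of type $(K,\Psi)$, and a non-zero class in its first de Rham cohomology over $\Qbar$ on which $K$ acts through $\sigma$. Let $p(\Psi,\sigma)$ be the integral of this class over a non-zero rational cycle. It is non-zero, and well defined up to $\sim$. We have
\begin{equation}\label{eqperiods}
p(\Psi\sigma',\sigma\sigma')\sim p(\Psi,\sigma)\qquad\mbox{ and }\qquad p(\Psi,\sigma)\,p(\overline\Psi,\sigma)\sim\pi,
\end{equation}
by twisting the action of $K$ and by Riemann's relations. We also use Shimura's monomial relations \cite{ShimuraPeriods}, which follow as well from Deligne's theorem on Hodge cycles \cite{Deligne}. Viewing a CM type as the sum of its elements in $\Z[{\rm Gal}(K/\Q)]$, they state that
\begin{equation}\label{eqshimura}
\sum_\Psi n_\Psi\Psi=0\quad\mbox{ implies }\quad\prod_\Psi p(\Psi,{\rm id})^{n_\Psi}\sim1.
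\end{equation}

Fix a CM type $\Phi=\{\sigma_1,\ldots,\sigma_g\}$ with $\sigma_1={\rm id}$, and let $\Phi'=\{\overline\sigma_1,\sigma_2,\ldots,\sigma_g\}$. Fix values $p_j$ of $p(\Phi,\sigma_j)$ and $p'_j$ of $p(\Phi',\sigma_j)$, and put
$$u=(u_1,\ldots,u_g),\qquad u_j=p_j/p'_j.$$
The following result is proved in \S\ref{secgeom}.

\begin{Prop}\label{propgeom}
There exist finitely many $G$-data, each with $\tau\geq3g$, and a constant $c_2\geq3$, with the following property. For every integer $D\geq c_2$, one of these data has at least $D^2/(c_2\log D)$ numbers which are $(D,c_2\log D)$-special for $u$.
\end{Prop}

Let us deduce Theorem \ref{thcm}. Take a constant $c_1$ valid for all these data, with $\theta=u$. Given $d\geq1$, put
$$m=\lceil\lambda d\log^2(2d)\rceil,\qquad D=m^g,\qquad h=c_2\log D,$$
where $\lambda$ is a large constant. Choose a set $W$ of $\lceil D^2/(c_2\log D)\rceil$ special numbers. The upper bound in \eqref{eqhyp} holds for $m$ large, because $m^\tau\geq D^3$. The lower bound holds as soon as $m\geq c_1c_2g(c_2g+1)\,d\log^2m$. Both are true for all $d$ if $\lambda$ is large enough. So $u_1,\ldots,u_g$ are algebraically independent, and the estimate of Theorem \ref{thcm} holds for $\xi=u$.

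Next we check that $\calP_K$ is algebraic over $\Q(u)$. The set $\{\sigma_1^{-1},\ldots,\sigma_g^{-1}\}$ is a CM type. Hence for every CM type $\Psi$ there are signs $\varepsilon_j$ such that
$$\Psi-\overline\Psi=\sum_{j=1}^g\varepsilon_j\big(\sigma_j^{-1}-\overline{\sigma_j^{-1}}\big)=\sum_{j=1}^g\varepsilon_j\big(\Phi\sigma_j^{-1}-\Phi'\sigma_j^{-1}\big).$$
Eqns. \eqref{eqperiods} and \eqref{eqshimura} give $p(\Psi,{\rm id})^2/\pi\sim\prod_ju_j^{\varepsilon_j}$. By \eqref{eqperiods} again, every $p(\Psi,\sigma)/\sqrt\pi$ is algebraic over $\Q(u)$. An abelian variety with complex multiplication by a subfield of $K$ has a power with complex multiplication by $K$. So the periods of any abelian variety split by $K$ are $\Qbar$-linear combinations of the $p(\Psi,\sigma)$, and the claim follows.

Finally let $\xi_1,\ldots,\xi_s\in\calP_K$. Fix a basis of $\Q(u,\xi)$ over $\Q(u)$, with $e$ elements. Choose $Q\in\Z[u]$ non-zero such that multiplication by each $Q\xi_i$ has a matrix with entries in $\Z[u]$. Let $P$ have degree at most $d$ and height $H$, with $P(\xi)\neq0$. The entries of the matrix of multiplication by $Q^dP(\xi)$ are integer polynomials in $u$, of degree $O(d)$ and height $O_d(H)$. Its determinant is therefore $P_1(u)$, where $P_1$ is a non-zero integer polynomial of degree $O(d)$ and height $O_d(H^e)$. As a complex matrix, it has $Q^dP(\xi)$ as an eigenvalue, and its other eigenvalues are $O_d(H)$. Hence
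$$|P_1(u)|\ll_dH^{e-1}|P(\xi)|.$$
The estimate for $u$, applied to $P_1$, proves Theorem \ref{thcm}.

\bigskip

To obtain Theorem \ref{thgamma} we take $K=\Q(e^{2i\pi/N})$. The Jacobian of the Fermat curve of degree $N$ is split by $K$ (see \cite{KR}). If $r,s\in\frac1N\Z$ and $r,s,r+s\notin\Z$, then the Beta value $B(r,s)$ is a non-zero algebraic multiple of one of its periods (see Rohrlich's appendix to \cite{Gross}). Put $\gamma(r)=\Gamma(r)/\sqrt\pi$. We get
$$\frac{\gamma(r)\gamma(s)}{\gamma(r+s)}=\frac{B(r,s)}{\sqrt\pi}\in\calP_K.$$
Let $r$ have exact denominator $N'\geq2$, dividing $N$. Taking the product over $s=r,2r,\ldots,(N'-2)r$ shows that $\gamma(r)^{N'-1}/\gamma((N'-1)r)\in\calP_K$. The reflection formula gives $\gamma((N'-1)r)\sim\gamma(r)^{-1}$, so $\gamma(r)\in\calP_K$. Theorem \ref{thgamma} now follows from Theorem \ref{thcm}. For its last assertion, note that any given number algebraic over all the $\gamma(r)$ is algebraic over finitely many of them.

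\subsection{Construction of the linear forms}\label{subsecconstr}

We begin the proof of Theorem \ref{thprinc}. The letter $C$ denotes positive constants, not always the same, which depend only on the $G$-datum and on $\theta$. We fix $d$, $m$, $D$, $h$, $W$ and the fields $K_w$, and put $M=\#W$. The integer $T$ will be large. From now on the symbols $O$ and $o$ refer to $T\to\infty$. They may depend on everything just fixed, but {\em never on $P$}.

Let $\calL$ be the $\Q[z]$-module generated by the functions
$$\theta^\mu f^\lambda,\qquad\mu\in\N^g,\quad\lambda\in\N^n,\quad|\mu|\leq m,\quad|\lambda|\leq m,$$
on the disk $|z-z_0|<R$. It is stable under $\partial=q\frac{\dd}{\dd z}$.

For $w\in W$, let $V_w\subset\C$ be the $K_w$-span of the $\theta^\mu$ with $|\mu|\leq2m$. Put $V=\prod_{w\in W}V_w$, so that $\calV(\calL)\subset V$. Consider the subgroup of $V_w$ generated by the sets $\calO_{K_w}\theta^\mu$ with $|\mu|\leq2m$, and $\calO_{K_w}\theta^\mu f^\lambda(w)$ with $|\mu|,|\lambda|\leq m$. It is finitely generated; we fix a $\Z$-basis of it, which is a $\Q$-basis of $V_w$.

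These bases give coordinates on $V^T$. We call $v\in V^T$ {\em integral} if its coordinates are integers, and denote by $\|\cdot\|$ the Hermitian norm on $V^T\otimes_\Q\C$ in these coordinates. Thus an integral vector is a family of $MT$ linear forms with integer coefficients, indexed by the pairs $(w,t)$. Their values are given by the $\C$-linear map
$$\ev:V^T\otimes_\Q\C\to(\C^W)^T$$
which extends the inclusion of $V^T$. Its operator norm does not depend on $T$.

Let $P\neq0$ have degree at most $d$ and height $H$. A {\em vector of the first kind} is an element of $V^T$ which is zero except at one position $(w,t)$, where its entry is
$$\beta\,\theta^\mu P(\theta),$$
with $|\mu|\leq2m-d$ and $\beta$ in a fixed $\Z$-basis of $\calO_{K_w}$. Such a vector $v$ is integral, and
\begin{equation}\label{eqfirst}
\|v\|=O(H),\qquad\|\ev(v)\|=O(|P(\theta)|).
\end{equation}
Let $U_1\subset V^T$ be the $\Q$-span of these vectors. Among the polynomials of degree at most $2m$ over $K_w$, the span of the $X^\mu P$ with $|\mu|\leq2m-d$ has codimension at most $d(2m+1)^{g-1}$. Evaluating at $\theta$ gives
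\begin{equation}\label{eqdims}
\dim U_1\leq MTD(2m+1)^g,\qquad\dim(V^T/U_1)\leq MTDd(2m+1)^{g-1}.
\end{equation}
We do not assume here that $P(\theta)\neq0$.

\subsection{Arithmetic and analytic estimates}\label{subsecestim}

Let $\mathcal F_T$ be the set of functions $z^l\theta^\mu f^\lambda$ with $0\leq l\leq2T$ and $|\mu|,|\lambda|\leq m$. For $\alpha\in\Q[z]$, we write $\alpha J_T(F)$ for the vector obtained from $J_T(F)$ by multiplying each entry of index $(w,t)$ by $\alpha(w)$.

\begin{Lem}\label{lemestim}
For every $T$ there exist $\alpha\in\Q[z]$ with no zero in $W$, and a real number $B\geq1$ with
\begin{equation}\label{eqB}
\log B\leq CT(h+\log m)+o(T),
\end{equation}
such that:
\begin{itemize}
\item[$(i)$] For every $F\in\mathcal F_T$, the vector $\alpha J_T(F)$ is integral and $\|\alpha J_T(F)\|\leq B$.
\item[$(ii)$] Consider the complex matrix with rows $\ev(\alpha J_T(F))$, $F\in\mathcal F_T$. Each of its minors of size $s$ has modulus at most $B^s2^{-s^2/2}$.
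\end{itemize}
\end{Lem}

We call the vectors $\alpha J_T(F)$, $F\in\mathcal F_T$, {\em vectors of the second kind}.

\begin{proof}
By induction from Eq. \eqref{eqBt}, the entries of $B_t$ have degree at most $Ct$ and length (the sum of the moduli of the coefficients) at most $e^{Ct}$. Let $F=z^l\theta^\mu f_{i_1}\cdots f_{i_a}\in\mathcal F_T$, with $a\leq m$, and let $t<T$. Leibniz' formula gives
$$\frac{q^tF^{(t)}}{t!}=\theta^\mu\sum_{t_0+\cdots+t_a=t}\binom{l}{t_0}q^{t_0}z^{l-t_0}\prod_{j=1}^a(B_{t_j}f)_{i_j}=\sum_{|\lambda|\leq m}Q_\lambda(z)\,\theta^\mu f^\lambda.$$
Here the $Q_\lambda\in\Q[z]$ have length at most $e^{CT+o(T)}$, and degree at most an integer $b\leq CT$. The $j$-th largest of $t_1,\ldots,t_a$ is at most $T/j$. So a common denominator of all $Q_\lambda$ is
$$\delta=\prod_{j=1}^m\delta_{\lfloor T/j\rfloor}\leq e^{CT\log m}.$$

Let $w\in W$, and let $\mathfrak a$ be its denominator ideal in $\Q(w)$. With $\sigma$ running through the embeddings of $\Q(w)$, we have
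$${\rm N}(\mathfrak a)\prod_\sigma\max(1,|\sigma w|)=e^{[\Q(w):\Q]h(w)}.$$
By Minkowski's theorem there is a non-zero $\alpha_w\in\mathfrak a^b$ such that
$$|\sigma\alpha_w|\leq c_w\,e^{bh(w)}\max(1,|\sigma w|)^{-b}\quad\mbox{ for all }\sigma,$$
where $c_w$ depends only on $\Q(w)$. For $0\leq j\leq b$, the number $\alpha_ww^j$ is then an algebraic integer, and all its conjugates are $O(e^{bh})$.

We make this choice for one $w$ in each conjugacy class over $\Q$ which meets $W$. By the Chinese remainder theorem there is $\alpha\in\Q[z]$ with $\alpha(w)=\delta\alpha_w$ for each of these $w$. For every $w\in W$, it follows by conjugation that $\alpha(w)\neq0$, and that $\alpha(w)$ and the $\alpha(w)Q_\lambda(w)$ are integers of $K_w$ whose conjugates have modulus at most $e^{CT(h+\log m)+o(T)}$. In view of the choice of the basis of $V_w$, this proves $(i)$.

For $(ii)$, write $F=\sum_{j\geq0}a_j(F)\,y_j$, where $y_j=((z-z_0)/R)^j$. Cauchy's inequality gives $|a_j(F)|\leq e^{CT+o(T)}$. On the circle of radius $R/4$ around $w\in W$ we have $|y_j|\leq2^{-j}$. Hence, for $t<T$,
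$$\Big|\alpha(w)\frac{q(w)^t}{t!}y_j^{(t)}(w)\Big|\leq e^{CT(h+\log m)+o(T)}\,2^{-j}.$$
By the Cauchy--Binet formula, a minor of size $s$ has modulus at most
$$s!^2\,e^{s(CT(h+\log m)+o(T))}\sum_{0\leq j_1<\cdots<j_s}2^{-j_1-\cdots-j_s}.$$
The sum is at most $2^{s-s(s-1)/2}$, and $s!\leq(MT)^s$. This proves $(ii)$.
\end{proof}

\subsection{Application of the zero estimate}\label{subsecappl}

Let $U\subset V^T$ be the $\Q$-span of the vectors of both kinds.

\begin{Lem}\label{lemsection}
Assume that $c_1$ is large enough. For every $T$ beyond a bound independent of $P$, there is a $\C$-linear map $\Theta:(\C^W)^T\to U\otimes_\Q\C$, of norm $O(1)$, such that $\ev\circ\Theta$ is the identity.
\end{Lem}

\begin{proof}
Let $s(m)$ be the dimension of the $\Q$-span of the numbers $\theta^\mu$, $|\mu|\leq m$. By Hilbert's theorem it is a polynomial in $m$ for $m$ large, so $s(2m)\leq Cs(m)$. Therefore
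$$\nu(\calL)\leq\dim V\leq CMD\,s(m).$$

Choose $\tau$ of the functions $f_i$ which are algebraically independent over $\C(z)$. Multiply the monomials of degree at most $m$ in these functions by the elements of a basis of the above $\Q$-span. The products are linearly independent over $\Q(z)$. So
$$\rk\calL\geq s(m)\binom{m+\tau}{\tau}\geq s(m)\frac{m^\tau}{\tau!}.$$
If $c_1$ is large, the upper bound in \eqref{eqhyp} gives $\nu(\calL)<\rk\calL$. Let $S$ be provided by Theorem \ref{thinterp}. It depends neither on $T$ nor on $P$.

For $T$ large, every element of $\calL$ of degree less than $T$ is a $\Q$-linear combination of elements of $\mathcal F_T$. Theorem \ref{thinterp} and Eq. \eqref{equnit} then yield
$$U\supset\alpha\,\calV(S)^T=\calV(S)^T.$$
Fix $e_1,\ldots,e_M\in\calV(S)$ forming a $\C$-basis of $\C^W$. Let $\Theta_0:\C^W\to\calV(S)\otimes_\Q\C$ send $e_i$ to $e_i\otimes1$. We take for $\Theta$ the direct sum of $T$ copies of $\Theta_0$.
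\end{proof}

\subsection{Siegel's determinant argument}\label{subsecdet}

Put $k=MT$. Let $T$ be large, and assume that
\begin{equation}\label{eqsmall}
|P(\theta)|\leq2^{-k}.
\end{equation}
Choose a basis of $U_1$ made of $n_1$ vectors of the first kind. Complete it with $n_2$ vectors of the second kind to a basis $(v_i)_{1\leq i\leq n_0}$ of $U$. The numbers $n_1$ and $n_2$ are bounded by \eqref{eqdims}, so $n_0=n_1+n_2=O(T)$. Since the $v_i$ are integral and linearly independent,
$$1\leq\|v_1\wedge\cdots\wedge v_{n_0}\|.$$

Write $v_i=v_i'+v_i''$ with $v_i'=\Theta(\ev(v_i))$. The $v'_i$ lie in the image of $\Theta$, of dimension $k$. The $v''_i$ lie in the kernel of $\ev$ on $U\otimes\C$, of dimension $n_0-k$, and $\|v''_i\|=O(\|v_i\|)$. When we expand the exterior product, only the terms with exactly $k$ factors $v'_i$ can be non-zero. There are at most $2^{n_0}$ of them. Since $\Theta$ has norm $O(1)$ and $\|v_i\|\geq1$, we obtain a set $I$ of $k$ indices such that
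$$1\leq e^{O(T)}\,\big|\det(\ev(v_i))_{i\in I}\big|\,\prod_{i=1}^{n_0}\|v_i\|.$$
By \eqref{eqfirst} and Lemma \ref{lemestim} $(i)$, the product is at most $e^{O(T)}H^{n_1}B^{n_2}$.

Let $a$ be the number of $i\in I$ for which $v_i$ is of the first kind. We expand the determinant along these rows, and use \eqref{eqfirst}, \eqref{eqsmall} and Lemma \ref{lemestim} $(ii)$. This gives
$$\big|\det(\ev(v_i))_{i\in I}\big|\leq e^{o(T^2)}B^k\,2^{-ak-(k-a)^2/2}\leq e^{o(T^2)}B^k\,2^{-k^2/2}.$$
Therefore
$$\frac{\log2}{2}\,k^2\leq n_1\log H+(n_2+k)\log B+o(T^2).$$
Dividing by $k=MT$, and using \eqref{eqdims} and \eqref{eqB}, we get
$$\frac{\log2}{2}\,MT\leq D(2m+1)^g\log H+CDd\,m^{g-1}(h+\log m)\,T+o(T).$$
If $c_1$ is large, the lower bound in \eqref{eqhyp} shows that the second term on the right is at most $MT/10$. So there is an integer $T_0$, independent of $P$, such that for $T\geq T_0$ assumption \eqref{eqsmall} implies
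$$MT\leq5D(2m+1)^g\log H.$$

Now let $T$ be the least integer, at least $T_0$, for which this inequality is false. Then \eqref{eqsmall} is false too, and
$$|P(\theta)|>2^{-MT}\geq2^{-M(T_0+1)}H^{-5D(2m+1)^g}.$$
This proves Theorem \ref{thprinc}, provided $c_1\geq5\cdot3^g$.

\section{Geometric part of the proof}\label{secgeom}

It remains to prove Proposition \ref{propgeom}. We recall the results we need on Shimura curves in \S\ref{subseccurve}. We construct the $G$-data in \S\ref{subsecdata}, and the special points in \S\ref{subsecpoints}.

\subsection{The Shimura curve}\label{subseccurve}

Let $K^+$ be the maximal totally real subfield of $K$. Let $E$ and $E'$ be abelian varieties over $\Qbar$ with complex multiplication by $\calO_K$, of types $\Phi$ and $\Phi'$, whose first homology groups are both isomorphic to $\calO_K$. We choose on each a polarization inducing complex conjugation on $K$. Let $E_0=E\times E'$. We denote by $\psi$ the Riemann form of the product polarization on $\Lambda=H_1(E_0(\C),\Z)=\calO_K^2$, and we fix a basis of the 3-torsion of $E_0$.

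Consider abelian varieties of dimension $2g$ equipped with:
\begin{itemize}
\item an action of $\calO_K$ whose character on the Lie algebra is $\Phi+\Phi'$;
\item a polarization of the same degree as that of $E_0$, inducing complex conjugation on $K$;
\item a basis of the 3-torsion.
\end{itemize}
They have a fine moduli scheme $\calM$, of finite type over $K$, with a universal family $\calA$. The signature is $(1,1)$ at $\sigma_1$, and definite at $\sigma_2,\ldots,\sigma_g$. We use the following known results.

\medskip

\noindent{\bf (a) Uniformization} (see \cite{ShimuraFamilies} and \cite[\S\S 5 and 8]{Kottwitz}). Since $g\geq2$, the scheme $\calM$ is a smooth projective curve, possibly disconnected. Let $x\in\calM(\C)$. The monodromy group acting on $H_1(\calA_x,\Q)$ contains an arithmetic subgroup of
$$G={\rm Res}_{K^+/\Q}\,{\rm SU}(H_1(\calA_x,\Q)),\qquad\mbox{ where }\quad G(\R)\simeq{\rm SU}(1,1)\times{\rm SU}(2)^{g-1}.$$

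\noindent{\bf (b) Density} \cite{Borel}. An arithmetic subgroup of a connected, almost $\Q$-simple group with non-compact real points is Zariski dense. This applies to $G$. Note that $G(\C)={\rm SL}_2(\C)^g$, where the $j$-th factor acts on the $\sigma_j$-eigenspace of $H_1(\calA_x,\C)$.

\medskip

\noindent{\bf (c) Denominators} \cite[Chapter IV, \S 5, and Appendix to Chapter V]{Andre}. The Gauss--Manin connection of a smooth projective scheme over $\Q(z)$ satisfies Galochkin's condition, in any basis.

\medskip

\noindent{\bf (d) Heights} \cite{Faltings}. An isogeny of degree $e$ changes the stable Faltings height $h_F$ by at most $\frac12\log e$. If $z$ is a rational function, defined over $\Qbar$, on a component of $\calM$, then
$$h(z(x))\ll\max(1,h_F(\calA_x))$$
for algebraic points $x$ of this component. Indeed, after a finite covering and an isogeny, the family is principally polarized and has a theta structure. It is not isotrivial, so the theta height is a Weil height attached to a divisor of positive degree on the base. It is compared with $h_F$ in \cite{Pazuki}.

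\medskip

We fix a number field $k_0\supset K$ over which the following are defined: the components of $\calM_\C$; the varieties $E$ and $E'$ with their $\calO_K$-actions, polarizations and 3-torsion points; and the eigenclasses on $E$ and $E'$ whose integrals over the cycle $1\in\calO_K$ are the numbers $p_j$ and $p'_j$.

\subsection{The differential systems}\label{subsecdata}

Let $X$ be a component of $\calM$ over $k_0$, and $x_0\in X(\C)$. Choose $z\in k_0(X)$ which is regular at $x_0$, with non-zero differential there. It identifies a neighborhood of $x_0$ with an open disk, which contains a closed disk $|z-z_0|\leq R$ centered at $z_0=z(x_0)$. By compactness, finitely many of the smaller disks $|z-z_0|<R/4$ cover $\calM(\C)$. We attach a $G$-datum to each of them.

The field $k_0(X)$ is a finite extension of $\Q(z)$. So the generic fiber of $\calA$ over $X$ is a smooth projective scheme over $\Q(z)$. Let $(\omega_i)$ be a $\Q(z)$-basis of its first de Rham cohomology. After multiplying by a polynomial in $\Q[z]$, we may assume that the $\omega_i$ are regular wherever $z$ is finite.

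For $1\leq j\leq g$, let $(\gamma_{j,1},\gamma_{j,2})$ be a $K$-basis of the $\sigma_j$-eigenspace of $H_1(\calA_{x_0},\Q)\otimes_\Q K$. We transport it over the disk. Let $f$ be the vector whose entries are all the functions
\begin{equation}\label{eqdeff}
f_{i,j,b}=\frac1{p'_j}\int_{\gamma_{j,b}}\omega_i,\qquad1\leq j\leq g,\quad b\in\{1,2\}.
\end{equation}
They are holomorphic near the closed disk. The vector $f$ is a solution of the direct sum of $2g$ copies of the Gauss--Manin system. By (c) we obtain a $G$-datum.

Let us check that $\tau\geq3g$. For each $j$ there are indices $i,i'$ such that
$$Y_j=\begin{pmatrix}f_{i,j,1}&f_{i,j,2}\\ f_{i',j,1}&f_{i',j,2}\end{pmatrix}$$
has a determinant which is not identically zero. Take three entries from each $Y_j$, and suppose that these $3g$ functions satisfy a polynomial relation over $\C[z]$. The relation persists under analytic continuation along loops in $X$. By (a) and (b), it remains true when each $Y_j$ is replaced with $Y_jN_j$, for arbitrary $N_1,\ldots,N_g\in{\rm SL}_2(\C)$. For generic $z$, the chosen entries of the $Y_jN_j$ range over a dense subset of $\C^{3g}$. So the relation is trivial.

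\subsection{The special points}\label{subsecpoints}

Let $p>3$ be a prime which splits completely in $K$ and does not divide the discriminant of $\psi$. Choose one prime ideal $\mathfrak p$ of $K$ above $p$. The form $\psi$ induces a perfect pairing between $\Lambda_{\mathfrak p}$ and $\Lambda_{\overline{\mathfrak p}}$. For $c\in(\Z/p\Z)^*$ we define an $\calO_K$-lattice $\Lambda^{p,c}\subset K^2$ by its completions:
\begin{itemize}
\item at $\mathfrak p$ it is $\{(y,y')\in\Lambda_{\mathfrak p},\ y'\equiv cy\bmod\mathfrak p\}$;
\item at $\overline{\mathfrak p}$ it is the dual of this lattice with respect to $\psi$;
\item at all other primes it agrees with $\Lambda$.
\end{itemize}
The form $\psi$ is integral on $\Lambda^{p,c}$, with the same discriminant as on $\Lambda$, and the two lattices agree at 3. So the torus $(\Lambda\otimes\R)/\Lambda^{p,c}$ defines a point $x_{p,c}\in\calM(\C)$. Multiplication by $p$ induces an $\calO_K$-linear isogeny
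$$\chi:E_0\to\calA_{x_{p,c}},$$
of degree $p^{4g}$, with kernel $p^{-1}\Lambda^{p,c}/\Lambda$.

\begin{Lem}\label{lempoints}
The point $x_{p,c}$ and the isogeny $\chi$ are defined over an extension $k_{p,c}$ of $k_0$ of degree at most $p-1$. The number of pairs $(p,c)$ giving the same point of $\calM$ is bounded in terms of $K$.
\end{Lem}

\begin{proof}
An element of ${\rm Gal}(\Qbar/k_0)$ acts on the Tate module $\Lambda\otimes\Z_p$ through a pair of units of $\calO_K\otimes\Z_p$, and it multiplies $\psi$ by a $p$-adic unit. So it permutes the $p-1$ lattices $\Lambda^{p,c}\otimes\Z_p$. The kernel of $\chi$ is therefore defined over an extension $k_{p,c}$ of degree at most $p-1$. The same holds for the quotient, together with its $\calO_K$-action, its polarization and its 3-torsion points. As $\calM$ is a fine moduli scheme, the first assertion follows.

Assume that $x_{p,c}=x_{p',c'}$. Then there is a $K$-linear automorphism $\varepsilon$ of $K^2$, preserving $\psi$ and the complex structure, such that $\varepsilon\Lambda^{p,c}=\Lambda^{p',c'}$. At the place $\sigma_1$ the two coordinate axes carry opposite complex structures. So $\varepsilon$ is diagonal, and its entries satisfy $\varepsilon_1\overline\varepsilon_1=\varepsilon_2\overline\varepsilon_2=1$.

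Now $p$ is the only prime number at which $\Lambda^{p,c}$ is not the sum of its intersections with the axes. Hence $p'=p$. At every prime ideal other than $\overline{\mathfrak p}$, both lattices project onto the full ring of integers on each axis. So $\varepsilon_1$ and $\varepsilon_2$ are units there, and also at $\overline{\mathfrak p}$ because $\varepsilon_i\overline\varepsilon_i=1$. All their conjugates have modulus 1, so they are roots of unity. This proves the second assertion.
\end{proof}

Let $D$ be large, and consider all the above primes with $p\leq D/[k_0:\Q]$. By Chebotarev's theorem and Lemma \ref{lempoints}, they give $\gg D^2/\log D$ distinct points $x_{p,c}$. One of the finitely many disks $|z-z_0|<R/4$ contains $\gg D^2/\log D$ of them. Their coordinates $w=z(x_{p,c})$ are distinct. We discard the roots of $q$, which are bounded in number.

For each remaining $w$ we put $K_w=k_{p,c}$. This field contains $w$ and has degree at most $D$. By (d), we have $h_F(\calA_{x_{p,c}})\leq h_F(E_0)+2g\log p$, and therefore $h(w)\ll\log D$.

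Finally, at the point $x_{p,c}$ we have
$$\int_{\gamma_{j,b}}\omega_i=\int_{\chi_*^{-1}\gamma_{j,b}}\chi^*\omega_i.$$
The class $\chi^*\omega_i$ lies in $H^1_{\rm dR}(E_0/K_w)$. The cycle $\chi_*^{-1}\gamma_{j,b}$ lies in the $\sigma_j$-eigenspace of $H_1(E_0(\C),\Q)\otimes K$, so only the $\sigma_j$-eigenclasses of $E$ and $E'$ contribute. The integral therefore belongs to $K_wp_j+K_wp'_j$. By Eq. \eqref{eqdeff},
$$f_{i,j,b}(w)\in K_w+K_wu_j.$$
Hence these numbers $w$ are $(D,c_2\log D)$-special for $u$, if $c_2$ is large enough. This completes the proof of Proposition \ref{propgeom}, and of Theorems \ref{thgamma} and \ref{thcm}.

\begin{thebibliography}{99}

\bibitem{Andre} Y. Andr\'e, {\em $G$-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.

\bibitem{BDGP} K. Barr\'e-Sirieix, G. Diaz, F. Gramain and G. Philibert, Une preuve de la conjecture de Mahler--Manin, {\em Invent. Math.} {\bf 124} (1996), 1--9.

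\bibitem{Bertrand} D. Bertrand, Le th\'eor\`eme de Siegel--Shidlovsky revisit\'e, in {\em Number theory, analysis and geometry}, Springer, 2012, 51--67.

\bibitem{BB} D. Bertrand and F. Beukers, \'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es, {\em Ann. Sci. \'Ecole Norm. Sup.} (4) {\bf 18} (1985), 181--192.

\bibitem{Borel} A. Borel, Density and maximality of arithmetic subgroups, {\em J. reine angew. Math.} {\bf 224} (1966), 78--89.

\bibitem{Bruiltet} S. Bruiltet, D'une mesure d'approximation simultan\'ee \`a une mesure d'irrationalit\'e: le cas de $\Gamma(1/4)$ et $\Gamma(1/3)$, {\em Acta Arith.} {\bf 104} (2002), 243--281.

\bibitem{Chud} G. V. Chudnovsky, {\em Contributions to the theory of transcendental numbers}, Math. Surveys and Monographs 19, Amer. Math. Soc., 1984.

\bibitem{Deligne} P. Deligne, Hodge cycles on abelian varieties (notes by J. S. Milne), in {\em Hodge cycles, motives, and Shimura varieties}, Lecture Notes in Math. 900, Springer, 1982, 9--100.

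\bibitem{Faltings} G. Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, {\em Invent. Math.} {\bf 73} (1983), 349--366.

\bibitem{Fischler} S. Fischler, Shidlovsky's multiplicity estimate and irrationality of zeta values, {\em J. Austral. Math. Soc.} {\bf 105} (2018), 145--172.

\bibitem{FischlerSiegel} S. Fischler, Linear independence of odd zeta values using Siegel's lemma, arXiv:2109.10136.

\bibitem{Gaudron} \'E. Gaudron, Mesures d'ind\'ependance lin\'eaire de logarithmes dans un groupe alg\'ebrique commutatif, {\em Invent. Math.} {\bf 162} (2005), 137--188.

\bibitem{Goel} D. Goel, The Rohrlich--Lang conjecture holds; abelian and mixed Tate periods are disjoint, preprint, Hexagon 2612.01638v1, 2026.

\bibitem{Gross} B. H. Gross, On the periods of abelian integrals and a formula of Chowla and Selberg (with an appendix by D. E. Rohrlich), {\em Invent. Math.} {\bf 45} (1978), 193--211.

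\bibitem{KR} N. Koblitz and D. Rohrlich, Simple factors in the Jacobian of a Fermat curve, {\em Canad. J. Math.} {\bf 30} (1978), 1183--1205.

\bibitem{Kottwitz} R. Kottwitz, Points on some Shimura varieties over finite fields, {\em J. Amer. Math. Soc.} {\bf 5} (1992), 373--444.

\bibitem{Laurent} M. Laurent, Sur quelques r\'esultats r\'ecents de transcendance, {\em Ast\'erisque} {\bf 198--200} (1991), 209--230.

\bibitem{Mahler} K. Mahler, On the approximation of $\pi$, {\em Indag. Math.} {\bf 15} (1953), 30--42.

\bibitem{OpenAI} OpenAI, Monodromy and algebraic relations among periods, preprint, December 2026.

\bibitem{Pazuki} F. Pazuki, Theta height and Faltings height, {\em Bull. Soc. Math. France} {\bf 140} (2012), 19--49.

\bibitem{Philippon} P. Philippon, Mesures d'approximation de valeurs de fonctions analytiques, {\em Acta Arith.} {\bf 88} (1999), 113--127.

\bibitem{Shid} A. B. Shidlovsky, {\em Transcendental numbers}, de Gruyter Studies in Math. 12, de Gruyter, 1989.

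\bibitem{ShimuraFamilies} G. Shimura, On analytic families of polarized abelian varieties and automorphic functions, {\em Ann. of Math.} {\bf 78} (1963), 149--192.

\bibitem{ShimuraPeriods} G. Shimura, Automorphic forms and the periods of abelian varieties, {\em J. Math. Soc. Japan} {\bf 31} (1979), 561--592.

\bibitem{Wald} M. Waldschmidt, Transcendence of periods: the state of the art, {\em Pure Appl. Math. Q.} {\bf 2} (2006), 435--463.

\bibitem{Xiang} L. Xiang, Joint algebraic independence of Gamma values, prime logarithms, odd zeta and even beta values, arXiv:2612.21001.

\end{thebibliography}

\end{document}
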